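\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=25mm]{geometry}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\TT}{\mathbb T}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cW}{\mathcal W}
\newcommand{\cC}{\mathcal C}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\dd}{\,\mathrm d}
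\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\ent}{ent}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=*,itemsep=3pt,topsep=4pt}

\title{\bfseries Sharp Exceptional Sets in Kotani's Theorem\\[0.2em]
for Nondeterministic Potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle\vspace{-3em}

\begin{abstract}
We study the zero set of the Lyapunov exponent for one-dimensional discrete Schr\"odinger operators with bounded nondeterministic ergodic potentials. Kotani's theorem states that this set is Lebesgue null. We prove that it is a countable union of Beurling--Carleson sets, apart from a set of Hausdorff dimension zero.
Conversely, for every Beurling--Carleson set of diameter less than two, we construct a nondeterministic ergodic potential whose transfer matrices are uniformly bounded on that set. The construction combines a Newton scheme with a lower bound on the volume of the finite potentials that it produces.
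Together these results determine the size of the exceptional set in Kotani's theorem. For a regular gauge $h$, the zero set has vanishing Hausdorff $h$-measure for every nondeterministic potential if and only if $\int_0\dd t/h(t)$ diverges. In particular, the theorem holds for the gauge $t\log(1/t)$, it fails for $t\log^{1+\varepsilon}(1/t)$, and the zero set can have Hausdorff dimension one.
\end{abstract}

\noindent\textbf{2020 Mathematics Subject Classification.}
Primary 47B80; Secondary 37H15, 47B36, 60G25.\par
\vspace{0.3em}
\noindent\textbf{Keywords.}
ergodic Schr\"odinger operators, Kotani theory, Lyapunov exponents,
Beurling--Carleson sets, Hausdorff measures, differential entropy.

\section{Introduction}\label{secintro}

The Lyapunov exponent of an ergodic Schr\"odinger operator measures how fast solutions grow at a given energy. Its zeros carry the absolutely continuous spectrum, and they are the energies at which the usual proofs of localization break down. For random potentials this raises two questions. How large can the set of zeros be, and on which sets of energies can all solutions stay bounded? We study both under the sole assumption that the past of the potential does not determine its future.

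For nonconstant independent identically distributed potentials, Furstenberg's theorem gives a positive exponent at every energy \cite{Furstenberg}. Kotani \cite{Kotani}, and Simon \cite{Simon} in the discrete case, proved that nondeterminism alone gives positivity at Lebesgue-almost every energy. Zeros do occur, for instance in the random dimer model \cite{DBG}. The need to pass from almost every energy to a larger set is discussed in Damanik's survey \cite{Damanik}, and the known improvements use special properties of the law. The exceptional set is finite for random word models \cite{DSS} and for block factors \cite{DGK}. Avila, Damanik, and Zhang showed that it is discrete for a class of H\"older potentials over hyperbolic systems \cite{ADZ}. Pastur and Shamis recently showed that it is empty for functions of Markov chains with an $L^2$ norm gap \cite{PS}. For general nondeterministic potentials, we know of no published bound on its size beyond Kotani's, and of no example in which it has positive dimension.

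We formulate these questions for a bounded, real, stationary ergodic process $V=(V_n)_{n\in\ZZ}$ and the operator
\[
 (H_Vu)_n=u_{n+1}+u_{n-1}+V_nu_n
\]
on $\ell^2(\ZZ)$. The potential is \emph{nondeterministic} if $V_0$ is not almost surely a function of $(V_n)_{n<0}$. We write $L$ for the Lyapunov exponent and $\cZ=\{E\in\RR:L(E)=0\}$. A compact set $K\subset\RR$ is a \emph{Beurling--Carleson set} if it is Lebesgue null and its bounded complementary intervals $I$ satisfy
\[
 \sum_I|I|\log\frac1{|I|}<\infty.
\]

Perturbation theory indicates why these sets are relevant. At weak coupling, $L(2\cos k)$ is proportional, to second order, to the spectral density of $V$ at frequency $2k$. Izrailev and Krokhin used this formula to design correlated potentials with apparent mobility edges \cite{IK}. The Szeg\H o--Kolmogorov theorem requires the spectral density of a nondeterministic process to have an integrable logarithm, and Beurling--Carleson sets are the zero sets of H\"older continuous functions with this property \cite{Carleson}. However, the second-order formula says nothing about exact zeros at a fixed coupling, and we do not use it.

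We first bound the zero set from above. A complex-energy form of the entropy inequality of Furstenberg and Ledrappier \cite{Furstenberg,Ledrappier} shows that $\log L$ is locally integrable. We deduce in Theorem~\ref{thmstructure} that
\begin{equation}\label{eqintro-structure}
 \cZ=\cZ_0\cup\bigcup_{p\ge1}K^{(p)},
\end{equation}
where $\dim_H\cZ_0=0$ and each $K^{(p)}$ is a Beurling--Carleson set. Unlike the results of \cite{ADZ,DGK,DSS,PS}, this requires no mixing, independence, or regularity of the potential.

Our main construction is the converse. For every Beurling--Carleson set $K\subset(0,2)$, Theorem~\ref{thmrealization} provides an arbitrarily small nondeterministic ergodic potential whose transfer matrices $A_{[a,b]}$ satisfy
\begin{equation}\label{eqintro-bounded}
 \sup_{E\in K}\ \sup_{a\le b}\|A_{[a,b]}(E,V)\|\le C
 \qquad\text{almost surely}.
\end{equation}
Reflection is removed on shrinking neighborhoods of $K$ by a Newton scheme, in the spirit of the reducibility theory of Dinaburg and Sinai \cite{DS}. In contrast to that theory, the scheme modifies the potential, and the modifications depend on its future values. They could therefore destroy nondeterminism. We prevent this by estimating the volume of the set of corrected finite potentials, using \v Sid\'ak's inequality much as Gluskin did in vector balancing \cite{Gluskin,Sidak}. The loss of entropy is summable over the scales under the Beurling--Carleson condition.

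The two results match. A compact set of diameter less than two satisfies \eqref{eqintro-bounded} for some nondeterministic potential if and only if it is a Beurling--Carleson set (Theorem~\ref{thmtransparent}). For every regular gauge $h$, we prove in Theorem~\ref{thmsharp} that
\begin{equation}\label{eqintro-gauge}
 \cH^h(\cZ)=0\ \text{ for every nondeterministic potential}
 \quad\Longleftrightarrow\quad
 \int_0\frac{\dd t}{h(t)}=\infty .
\end{equation}
Kotani's theorem is the case $h(t)=t$. It extends to $h(t)=t\log(1/t)$, but to no higher power of the logarithm.

Section~\ref{secsetup} fixes the model and recalls the classes of thin sets. Section~\ref{secupper} proves the entropy inequality and the decomposition \eqref{eqintro-structure}. Section~\ref{secwords} constructs finite potentials with small reflection and estimates their volume. Section~\ref{secsharp} passes to a stationary limit and proves the two characterizations. Appendix~\ref{appbasis} contains the basis lemma used in the Newton step.

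\section{Ergodic potentials and thin sets of energies}\label{secsetup}
We recall the standard facts on Lyapunov exponents and Weyl functions that are needed below; see \cite{DF,Simon}. We then record the relation between Beurling--Carleson sets and Hausdorff measures.

\subsection{The ergodic model}
Let $P$ be a shift-invariant ergodic probability on $[-B,B]^{\ZZ}$, with coordinates $V_n$ and expectation $\EE$. For $z\in\CC$ and $a\le b$, set
\[
 A_{[a,b]}(z,V)=
 \begin{pmatrix}z-V_b&-1\\1&0\end{pmatrix}\cdots
 \begin{pmatrix}z-V_a&-1\\1&0\end{pmatrix},
 \qquad
 L(z)=\lim_{n\to\infty}\frac1n\EE\log\|A_{[1,n]}(z,V)\|.
\]
The density of states $N$ is a compactly supported probability measure, and the Thouless formula reads
\begin{equation}\label{eqthouless}
 0\le L(z)=\int\log|z-x|\dd N(x)\qquad(z\in\CC).
\end{equation}
Hence $\cZ$ is bounded, $L$ is harmonic on the upper half-plane $\CC^+$, and $L(E+iy)$ decreases to $L(E)$ as $y\downarrow0$ for every real $E$.

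Let $H_V^{(n)}$ be the restriction of $H_V$ to $[n,\infty)$, and let $m_n(z)=\langle\delta_n,(H_V^{(n)}-z)^{-1}\delta_n\rangle$. For fixed $z\in\CC^+$, these Weyl functions take values in a fixed compact subset of $\CC^+$ and satisfy
\begin{equation}\label{eqweyl}
 m_n=\frac1{V_n-z-m_{n+1}},
 \qquad
 \EE\log|m_0(z)|=-L(z).
\end{equation}

Put $\cF_n=\sigma(V_k:k<n)$ and $\xi=V_0-\EE[V_0\mid\cF_0]$. The potential is nondeterministic exactly when $\sigma^2:=\EE\xi^2>0$. Reflection of $\ZZ$ preserves $L$, so nondeterminism in either direction suffices for our upper bounds. They therefore apply to all finitely valued potentials of positive entropy and to all nonconstant bounded potentials generated by the doubling map \cite{DK}.

\subsection{Beurling--Carleson sets and gauge functions}
For compact $K\subset\RR$, write $K_t=\{x:\dist(x,K)\le t\}$. We use the Beurling--Carleson condition in the equivalent form
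\begin{equation}\label{eqBC}
 \int_0^1\frac{|K_t|}{t}\dd t
 =\int_{K_1}\log\frac1{\dist(x,K)}\dd x<\infty .
\end{equation}
It passes to compact subsets and to bi-Lipschitz images. The empty set is allowed.

A \emph{regular gauge} is a continuous strictly increasing function $h$ on some interval $[0,t_0]$ such that $h(t)/t$ is nonincreasing and $h(t)=O(t^\alpha)$ for some $\alpha>0$. The associated Hausdorff measure is $\cH^h$. The following criterion is classical; compare \cite{BBC}.

\begin{lemma}[The gauge criterion]\label{lemgauge}
Let $h$ be a regular gauge. If $\int_0\dd t/h(t)=\infty$, then $\cH^h(K)=0$ for every Beurling--Carleson set $K$. If the integral converges, then $\cH^h(K)>0$ for some Beurling--Carleson set $K$.
\end{lemma}
\begin{proof}
The intervals of a grid of mesh $t$ that meet $K$ lie in $K_t$, so
$\cH^h(K)\le\liminf_{t\to0}|K_t|h(t)/t$. If this lower limit is positive, then $|K_t|/t\ge c/h(t)$ for small $t$. Together with \eqref{eqBC}, this proves the first assertion.

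For the second, define $\ell_n$ by $h(\ell_n)=2^{-n}h(t_0)$. Monotonicity of $h(t)/t$ gives $\ell_{n+1}\le\ell_n/2$. Let $K$ be the symmetric Cantor set whose $n$th generation consists of $2^n$ intervals of length $\ell_n$, and let $\mu$ be its natural probability measure. If $\ell_{n+1}\le t<\ell_n$, an interval of length $t$ has $\mu$-measure at most $2\cdot2^{-n}\le Ch(t)$. Hence $\cH^h(K)>0$. Moreover,
$|K_t|\le2^{n+1}(\ell_{n+1}+2t)\le Ct/h(t)$, which gives \eqref{eqBC}.
\end{proof}

\section{Entropy bounds and the structure of the zero set}\label{secupper}
The Lyapunov exponent bounds the information that one new value of the potential gives about the Weyl function. For a nondeterministic potential, this produces a nonzero bounded analytic function dominated by $\sqrt L$. The decomposition of $\cZ$ then follows from Harnack's inequality.

\subsection{Innovations of the Weyl function}
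Let $f(w)=(w-i)/(w+i)$. For $w\in\CC^+$, let $\pi_w(x)=\Im w/(\pi|x-w|^2)$ be the Poisson kernel, and write $\Ent(q)=-\int q\log q$ for the entropy of a density $q$.

\begin{lemma}[Entropy inequality at complex energies]\label{leminformation}
For every $z\in\CC^+$,
\[
 \EE\bigl|\EE[f(m_0(z))\mid\cF_1]-\EE[f(m_0(z))\mid\cF_0]\bigr|^2\le4L(z).
\]
\end{lemma}
\begin{proof}
Using regular conditional probabilities, define the random densities
\[
 q_0=\EE[\pi_{m_0}\mid\cF_0],\qquad
 q_1=\EE[\pi_{m_0}\mid\cF_1],\qquad
 \widetilde q=\EE[\pi_{m_1}\mid\cF_1].
\]
They are uniformly comparable to $(1+x^2)^{-1}$, so all the entropies below are bounded. Stationarity gives $\EE\Ent(\widetilde q)=\EE\Ent(q_0)$.

Since $\pi_{m_1+z}=\pi_{m_1}*\pi_z$, we have $\EE[\pi_{m_1+z}\mid\cF_1]=\widetilde q*\pi_z$. Concavity and translation invariance of entropy give $\Ent(\widetilde q*\pi_z)\ge\Ent(\widetilde q)$. The map $x\mapsto1/(V_0-x)$ is $\cF_1$-measurable and pushes $\pi_w$ forward to $\pi_{1/(V_0-w)}$. By \eqref{eqweyl}, it pushes $\widetilde q*\pi_z$ forward to $q_1$. Its derivative is the square of its value, so
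\[
 \Ent(q_1)=\Ent(\widetilde q*\pi_z)+2\int q_1(x)\log|x|\dd x .
\]
Because $\int\pi_w(x)\log|x|\dd x=\log|w|$, the last term has expectation $-2L(z)$. Finally, $\EE[q_1\mid\cF_0]=q_0$, and therefore
\[
 \EE\int q_1\log\frac{q_1}{q_0}
 =\EE\Ent(q_0)-\EE\Ent(q_1)\le2L(z).
\]
Pinsker's inequality $\|q_1-q_0\|_1^2\le2\int q_1\log(q_1/q_0)$ gives $\EE\|q_1-q_0\|_1^2\le4L(z)$. The lemma follows because $|f|=1$ on $\RR$ and $\int f\pi_w=f(w)$.
\end{proof}

\begin{proposition}[Logarithmic integrability]\label{proplog}
If the potential is nondeterministic, then
\[
 \int_\RR\frac{|\log L(E)|}{1+E^2}\dd E<\infty .
\]
\end{proposition}
\begin{proof}
The function $\Psi(z)=\EE[\xi f(m_0(z))]$ is bounded and analytic on $\CC^+$. Since $\xi$ is $\cF_1$-measurable and orthogonal to $L^2(\cF_0)$, Lemma~\ref{leminformation} and the Cauchy--Schwarz inequality give
\begin{equation}\label{eqPsi}
 |\Psi(z)|^2\le4\sigma^2L(z).
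\end{equation}
As $z\to\infty$, one has $m_0(z)=-z^{-1}-V_0z^{-2}+O(|z|^{-3})$ uniformly in $V$. Using $\EE\xi=0$, $\EE[\xi V_0]=\sigma^2$, and $f'(0)=-2i$, we obtain
$\Psi(z)=2i\sigma^2z^{-2}+O(|z|^{-3})$. Thus $\Psi\not\equiv0$.

The boundary values of a nonzero bounded analytic function on $\CC^+$ satisfy $\int\log|\Psi(E)|\,(1+E^2)^{-1}\dd E>-\infty$ \cite[Chapter~II]{Garnett}. Letting $\Im z\downarrow0$ in \eqref{eqPsi} controls the negative part of $\log L$. The positive part is controlled by \eqref{eqthouless}.
\end{proof}

\subsection{Decomposition of the zero set}
For an integer $p\ge1$, set
\begin{equation}\label{eqKp}
 K^{(p)}=\{E\in\RR:L(E+iy)\le p\,y^{1/p}\text{ for all }0<y\le1\}.
\end{equation}
This is a closed subset of $\cZ$, hence compact. Put $\cZ_0=\cZ\setminus\bigcup_pK^{(p)}$.

\begin{theorem}[Structure of the zero set]\label{thmstructure}
If the potential is nondeterministic, then every $K^{(p)}$ is a Beurling--Carleson set and $\cZ_0$ has Hausdorff dimension zero. If, in addition, the integrated density of states is H\"older continuous, then $\cZ$ itself is a Beurling--Carleson set.
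\end{theorem}
\begin{proof}
\emph{The regular zeros.}
Let $y=\dist(x,K^{(p)})\in(0,1]$, and let $E\in K^{(p)}$ be a point nearest to $x$. The points $x+iy$ and $E+iy$ are at hyperbolic distance at most one. Harnack's inequality gives
\[
 L(x)\le L(x+iy)\le3L(E+iy)\le3p\dist(x,K^{(p)})^{1/p}.
\]
The outer inequality also holds for $x\in K^{(p)}$. Taking logarithms and applying Proposition~\ref{proplog} proves \eqref{eqBC}.

\emph{The remaining zeros.}
For $E\in\cZ$, the Thouless formula gives
\[
 L(E+iy)=\frac12\int\log\Bigl(1+\frac{y^2}{(x-E)^2}\Bigr)\dd N(x)
 =\int_0^\infty N([E-t,E+t])\,\frac{y^2\dd t}{t(t^2+y^2)} .
\]
If $N([E-t,E+t])\le Ct^\alpha$ for all $t>0$, where $0<\alpha<1$, then $E\in K^{(p)}$ for some $p$ depending only on $C$ and $\alpha$. This proves the last assertion of the theorem.

It also shows that, for every $\alpha\in(0,1)$, each $E\in\cZ_0$ is the center of arbitrarily short intervals with $N([E-t,E+t])\ge t^\alpha$. The Vitali covering lemma then bounds the $\alpha$-dimensional Hausdorff measure of $\cZ_0$ by $10^\alpha$. Hence $\dim_H\cZ_0=0$.
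\end{proof}

\section{Finite potentials with small reflection}\label{secwords}
For a Beurling--Carleson set $K\subset(0,2)$, we construct open sets $\cW_j\subset\RR^{n_j}$ of finite potentials, called words, that are almost reflectionless near $K$. A concatenation of words from $\cW_j$ can be corrected to a word in $\cW_{j+1}$, and a random perturbation finds such a correction with a controlled probability. This gives $\Vol(\cW_j)\ge e^{-\lambda n_j}$ with $\lambda$ independent of $j$ (Proposition~\ref{propvolume}).

Assume $K\ne\varnothing$, and put
\[
 E(\theta)=2\cos(\theta/2),\qquad \omega(\theta)=e^{i\theta/2},\qquad
 \cK=\{\theta\in(0,\pi):E(\theta)\in K\}.
\]
Then $\cK$ is a Beurling--Carleson set. Fix a compact interval $J\subset(0,\pi)$ containing $\cK$ in its interior. Fix $r=800$, and for $\ell\ge1$ define
\begin{equation}\label{eqnorm}
 \|g\|_{(\ell)}=\max_{0\le s\le r}\ell^{-(s-3)_+}\|g^{(s)}\|_\infty .
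\end{equation}
This norm is nonincreasing in $\ell$ and submultiplicative up to a constant independent of $\ell$. Mollifying the indicator of $\cK_{3t/2}$ gives a smooth cutoff $\chi_t$ that equals one on $\cK_t$, is supported in $\cK_{2t}$, and satisfies $|\chi_t^{(s)}|\le C_st^{-s}$. Throughout this section, constants depend only on $J$ and on any indicated order of differentiation.

\subsection{Solution ratios and admissible words}
For $v\in\RR^n$, let $u_m=u_m(v,\theta)$, $0\le m\le n+1$, solve
\[
 u_{m+1}+u_{m-1}+v_mu_m=E(\theta)u_m\quad(1\le m\le n),
 \qquad u_0=1,\quad u_1=\omega(\theta).
\]
For $\theta\in J$, constancy of the Wronskian gives $\Im(u_{m+1}\overline{u_m})=\Im\omega\ge c>0$. The ratios $y_m=u_m/u_{m-1}$ are therefore smooth on $\RR^n\times J$, and
\[
 y_1=\omega,\qquad y_{m+1}=E-v_m-1/y_m .
\]
The zero word has $y_m=\omega$ for all $m$. We measure the reflection of $v$ by
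$X(v,\theta)=y_{n+1}(v,\theta)-\omega(\theta)$.

\begin{lemma}[Consequences of nearly free ratios]\label{lemratios}
There are $c_0,C_0>0$ with the following property. Suppose that $\theta\in J$ and $|y_m(v,\theta)-\omega(\theta)|\le c_0$ for $1\le m\le n+1$. Then, at this $\theta$:
\begin{enumerate}
\item $C_0^{-1}\le|u_m|\le C_0$, and $\|A_{[a,b]}(E(\theta),v)\|\le C_0$ for $1\le a\le b\le n$;
\item $|\partial_\theta^s(u_m^2)|\le(C_0n)^s$ for $1\le s\le n$, and $|\partial_\theta^sy_m|\le C_sn^s$ for every $s\ge0$.
\end{enumerate}
\end{lemma}
\begin{proof}
The identity $|u_m|^2=\Im\omega/\Im y_{m+1}$ gives the bounds on $u_m$. The matrix $U_m$ with columns $(u_{m+1},u_m)$ and $(\overline{u_{m+1}},\overline{u_m})$ has determinant $2i\Im\omega$, and $A_{[a,b]}=U_bU_{a-1}^{-1}$. This proves (i).

For complex $|z|\le1$, expand the transfer matrix in powers of $E(\theta+z)-E(\theta)$ and apply (i) to each factor. This gives
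$|u_m(v,\theta+z)|\le C(1+C|z|)^n\le Ce^{Cn|z|}$. Cauchy's estimate on the circle of radius $s/n$ gives the first bound in (ii), after enlarging $C_0$. Cauchy's estimate with radius $1/n$ and the quotient rule give the second.
\end{proof}

Let $n_0$ be a large integer, and define
\begin{equation}\label{eqscales}
\begin{gathered}
 R_j=\lceil n_j^{1/2}\rceil,\qquad G_j=\lceil n_j^{1/4}\rceil n_j,\qquad
 n_{j+1}=R_jn_j+2G_j,\\
 \varepsilon_j=n_j^{-100},\qquad \eta_0=1/n_0,\qquad\eta_{j+1}=\eta_j+1/n_j .
\end{gathered}
\end{equation}
Then $n_j^{3/2}\le n_{j+1}\le2n_j^{3/2}$ and $\eta_j\le3/n_0$. We require $\cK_{2/n_0}$ to lie in the interior of $J$. All estimates below hold once $n_0$ exceeds a threshold independent of $j$.

\begin{definition}[Admissible words]\label{defadmissible}
A word $v\in\RR^{n_j}$ belongs to $\cW_j$ if the following conditions hold.
\begin{enumerate}
\item $|v_m|<\eta_j$ for all $m$, and $|X(v,\theta)|<\varepsilon_j$ on $\cK_{1/n_j}$.
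\item There are $C^r$ functions $Y_1=\omega,Y_2,\ldots,Y_{n_j}$ on $J$, equal to $\omega$ near $\partial J$, such that
\[
 \|Y_m-\omega\|_{(n_j)}<\eta_j,
 \qquad Y_m=y_m(v,\cdot)\ \text{ on }\cK_{1/n_j}.
\]
\end{enumerate}
We call the $Y_m$ \emph{reference ratios} for $v$.
\end{definition}

The zero word is admissible. The set $\cW_j$ is open, because a word $v'$ close to $v$ has the reference ratios $Y_m+\chi_{1/n_j}(y_m(v',\cdot)-y_m(v,\cdot))$. In particular, $\Vol(\cW_0)>0$. Lemma~\ref{lemratios} applies to every $v\in\cW_j$ and $\theta\in\cK_{1/n_j}$.

\subsection{Concatenation and the Newton step}\label{subsecnewton}
Fix $j$. Write $n,\varepsilon,R,G$ for $n_j,\varepsilon_j,R_j,G_j$, and $n',\varepsilon'$ for $n_{j+1},\varepsilon_{j+1}$. Put $\delta=3(n')^4\varepsilon$. Then
\begin{equation}\label{eqsizes}
 \delta=O(n^{-94}),\qquad n'\delta^2=O(n^{-186}),\qquad
 \varepsilon'\ge2^{-100}n^{-150}.
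\end{equation}
Given $v^1,\ldots,v^R\in\cW_j$, form the padded word
\begin{equation}\label{eqpadded}
 v=(\underbrace{0,\ldots,0}_{G},v^1,\ldots,v^R,\underbrace{0,\ldots,0}_{G})\in\RR^{n'} .
\end{equation}
Concatenate reference ratios for the $v^i$, taking $Y_m=\omega$ on the padding and at $m=n'+1$. Define the errors
\[
 e_m=Y_{m+1}+1/Y_m+v_m-E\qquad(1\le m\le n').
\]
They vanish identically on the padding. On $\cK_{1/n}$ they vanish except at the last site of each $v^i$, where they equal $-X(v^i,\cdot)$. Thus $|e_m|\le\varepsilon$ on $\cK_{1/n}$.

For $1\le m\le n'$, define on $J$
\[
 \alpha_m=\frac{\Im\omega}{\Im Y_{m+1}}-1,
 \qquad\gamma_m=2\arg(Y_m/\omega).
\]
Extend both functions by zero to $[0,\pi]$. Then extend $\alpha_m$ to an even function and $\gamma_m$ to an odd function on $\TT=\RR/2\pi\ZZ$. Their $\|\cdot\|_{(n)}$ norms are $O(1/n_0)$. For all other $m\in\ZZ$ set $\alpha_m=\gamma_m=0$, and put
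\begin{equation}\label{eqpm}
 p_m(\theta)=(1+\alpha_m(\theta))
 \exp\Bigl(im\theta+i\sum_{l\le m}\gamma_l(\theta)\Bigr)
 \qquad(m\in\ZZ).
\end{equation}
These functions satisfy $p_m(-\theta)=\overline{p_m(\theta)}$. They give the first-order response of the reflection to a change of the word.

\begin{lemma}[Linearization of the reflection]\label{lemlinear}
Let $w\in\RR^{n'}$ satisfy $\|w\|_1\le2(n')^4\varepsilon$. On $\cK_{1/n}$,
\begin{gather}
 |y_m(v+w,\cdot)-Y_m|\le C\delta\quad(m\le n'+1),\qquad
 |u_m(v+w,\cdot)^2-p_m|\le Cn'\delta\quad(m\le n'),\label{eqclose}\\
 |X(v+w,\cdot)|\le C\Bigl|\sum_{m=1}^{n'}(e_m+w_m)p_m\Bigr|+Cn'\delta^2.\label{eqlinear}
\end{gather}
\end{lemma}
\begin{proof}
Set $\widetilde u_0=1$ and $\widetilde u_m=Y_1\cdots Y_m$. Then
$\widetilde u_{m+1}+\widetilde u_{m-1}=(E-v_m+e_m)\widetilde u_m$. The quantity
\[
 I_m=\Im(\widetilde u_{m+1}\overline{\widetilde u_m})=|\widetilde u_m|^2\Im Y_{m+1}
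\]
satisfies $I_0=\Im\omega$ and $I_m-I_{m-1}=|\widetilde u_m|^2\Im e_m=O(\varepsilon)I_m$. Hence $I_m=(1+O(n'\varepsilon))\Im\omega$. Comparing moduli and arguments with \eqref{eqpm} gives
\[
 \widetilde u_m^2=p_m+O(n'\varepsilon),\qquad|\widetilde u_m|\asymp1 .
\]

Write $u_m=u_m(v+w,\cdot)$ and $\rho_m=u_m/\widetilde u_m$. The two difference equations give
\begin{equation}\label{eqwronskian}
 W_m:=u_{m+1}\widetilde u_m-u_m\widetilde u_{m+1}
 =-\sum_{l=1}^m(e_l+w_l)\rho_l\widetilde u_l^2,
 \qquad
 \rho_{m+1}-\rho_m=\frac{W_m}{\widetilde u_m\widetilde u_{m+1}} .
\end{equation}
Here $\rho_0=\rho_1=1$ and $\sum_l|e_l+w_l|\le\delta$. Since $n'\delta$ is small, induction on $m$ gives $|W_m|\le C\delta$ and $|\rho_m-1|\le Cn'\delta$. Now
$y_{m+1}-Y_{m+1}=W_m/(u_m\widetilde u_m)$, which proves \eqref{eqclose}. Taking $m=n'$ and replacing $\rho_l\widetilde u_l^2$ by $p_l$ in \eqref{eqwronskian} proves \eqref{eqlinear}.
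\end{proof}

The next lemma removes the linear term. The padding in \eqref{eqpadded} allows the correction to be confined to the word.

\begin{lemma}[The linear correction]\label{lemcorrection}
There is $\varphi\in\RR^{n'}$ with $\|\varphi\|_2\le Cn'\varepsilon$ and
\[
 \Bigl|\sum_{m=1}^{n'}(e_m-\varphi_m)p_m\Bigr|\le Cn^{-196}
 \qquad\text{on }\cK_{1/(2n)} .
\]
\end{lemma}
\begin{proof}
Let $g_m=\chi_{1/(2n)}e_m$ on $J$. Extend it by zero to $[0,\pi]$, and to $\TT$ by $g_m(-\theta)=\overline{g_m(\theta)}$. Then $|g_m|\le\varepsilon$ and $|g_m^{(s)}|\le Cn^s$ for $s\le r$. Also $g_m=0$ unless $G<m\le n'-G$.

By Lemma~\ref{lembasis} with $\ell=n$, there is a unique $\varphi\in\ell^2(\ZZ)$ such that
\begin{equation}\label{eqexpansion}
 \sum_{m\in\ZZ}\varphi_mp_m=\sum_{m=1}^{n'}g_mp_m,
\end{equation}
and $\|\varphi\|_2\le Cn'\varepsilon$. Replacing $\theta$ by $-\theta$ and conjugating shows that $\overline\varphi$ solves the same equation. Hence $\varphi$ is real.

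The decay estimate in Lemma~\ref{lembasis}, applied to each $g_mp_m$, shows that $\varphi\in\ell^1(\ZZ)$ and
\[
 \sum_{m\notin[1,n']}|\varphi_m|
 \le Cn'\sum_{|d|>G}\Bigl(\frac n{|d|}\Bigr)^{r-3}
 \le Cn'n\Bigl(\frac nG\Bigr)^{r-4}\le Cn^{-196}.
\]
Thus \eqref{eqexpansion} holds pointwise. Restrict $\varphi$ to $[1,n']$ and use $g_m=e_m$ on $\cK_{1/(2n)}$.
\end{proof}

To estimate volumes, we need a whole set of corrections described by few linear constraints. For $\zeta\in\RR^{n'}$, put
\[
 \Lambda\zeta(\theta)=\sum_{m=1}^{n'}\zeta_m\,u_m(v,\theta)^2 .
\]
Let $\kappa=1/(2C_0n')$ and $\mathcal N=\kappa\ZZ\cap\cK_{1/(2n)}$. The intervals $[x,x+\kappa)$ with $x\in\mathcal N$ are disjoint subsets of $\cK_{1/n}$, so
\begin{equation}\label{eqnodes}
 \#\mathcal N\le Cn'|\cK_{1/n}| .
\end{equation}
Let $\cC(v)$ be the set of $\zeta\in\RR^{n'}$ satisfying
\begin{equation}\label{eqslabs}
 |\zeta_m|\le(n')^3\varepsilon\quad(1\le m\le n'),\qquad
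 |\Re\Lambda\zeta(x)|,\ |\Im\Lambda\zeta(x)|\le(\varepsilon')^3\quad(x\in\mathcal N).
\end{equation}

\begin{proposition}[The inductive step]\label{propstep}
One has $v-\varphi+\cC(v)\subset\cW_{j+1}$.
\end{proposition}
\begin{proof}
Let $\zeta\in\cC(v)$ and $w=\zeta-\varphi$. Then $\|w\|_1\le2(n')^4\varepsilon$, and $|v_m+w_m|<\eta_{j+1}$ for all $m$. By \eqref{eqclose}, Lemma~\ref{lemratios} applies to both $v$ and $v+w$ on $\cK_{1/n}$.

\emph{Interpolation between the nodes.}
Let $\theta\in\cK_{1/n'}$ and $s=\lceil\log_2(1/\varepsilon')\rceil$. Choose consecutive points $x_1<\cdots<x_s$ of $\kappa\ZZ$ with $\theta\in[x_1,x_2]$. Since $s=O(\log n)$, the interval $[x_1,x_s]$ lies in $\cK_{1/(2n)}$. On it, Lemma~\ref{lemratios} gives
$|(\Lambda\zeta)^{(s)}|\le\|\zeta\|_1(2\kappa)^{-s}$.

The distances from $\theta$ to the nodes are at most $\kappa,\kappa,2\kappa,\ldots,(s-1)\kappa$. Hence the $i$th Lagrange basis polynomial is bounded at $\theta$ by $\binom{s-1}{i-1}$, and $\prod_i|\theta-x_i|\le(s-1)!\,\kappa^s$. Lagrange's formula with remainder, applied to the real and imaginary parts, gives
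\begin{equation}\label{eqsampling}
 |\Lambda\zeta(\theta)|\le2^s(\varepsilon')^3+2^{1-s}\|\zeta\|_1
 \le2(\varepsilon')^2+2\delta\varepsilon' .
\end{equation}

\emph{The reflection.}
By \eqref{eqclose} with $w=0$, one has $\sum_m\zeta_mp_m=\Lambda\zeta+O(n'\delta^2)$. Combining \eqref{eqlinear}, Lemma~\ref{lemcorrection}, and \eqref{eqsampling}, we obtain on $\cK_{1/n'}$
\[
 |X(v+w,\cdot)|\le C\bigl(n^{-196}+(\varepsilon')^2+\delta\varepsilon'+n'\delta^2\bigr)<\varepsilon',
\]
where the last inequality uses \eqref{eqsizes}.

\emph{The new reference ratios.}
For $1\le m\le n'$, put $D_m=y_m(v+w,\cdot)-Y_m$ and
$Y_m'=Y_m+\chi_{1/n'}D_m$. Then $Y_1'=\omega$, and $Y'_m=y_m(v+w,\cdot)$ on $\cK_{1/n'}$. On $\cK_{1/n}$, each $Y_m$ is either $\omega$ or a solution ratio of one of the words $v^i$. Thus $D_m$ is smooth there, and Lemma~\ref{lemratios} and \eqref{eqclose} give
\[
 |D_m|\le C\delta,\qquad|D_m^{(2r)}|\le C(n')^{2r}.
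\]
On an interval of length at least $t$, the Landau--Kolmogorov inequality states that
$\|D^{(s)}\|_\infty\le C(t^{-s}\|D\|_\infty+t^{2r-s}\|D^{(2r)}\|_\infty)$ for $s\le2r$.
The components of $\cK_{1/n}$ have length at least $2/n$, so we may take $t=\delta^{1/(2r)}/n'$. This gives $|D_m^{(s)}|\le C\delta^{1/2}(n')^s$ for $s\le r$. Since $\chi_{1/n'}$ is supported in $\cK_{1/n}$,
\[
 \|Y_m'-\omega\|_{(n')}
 \le\|Y_m-\omega\|_{(n)}+C\delta^{1/2}(n')^3
 <\eta_j+1/n=\eta_{j+1}.
\]
All the conditions of Definition~\ref{defadmissible} hold.
\end{proof}

\subsection{The volume estimate}
The Beurling--Carleson condition is used only in the following proof. We recall \v Sid\'ak's inequality \cite{Sidak}: centered jointly Gaussian real variables $Z_i$ satisfy
$\PP\{|Z_i|\le a_i\text{ for all }i\}\ge\prod_i\PP\{|Z_i|\le a_i\}$.

\begin{proposition}[Bounded entropy cost]\label{propvolume}
There is $\lambda<\infty$ such that $\Vol(\cW_j)\ge e^{-\lambda n_j}$ for all $j$.
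\end{proposition}
\begin{proof}
\emph{A random correction.}
Use the notation of Section~\ref{subsecnewton}, and set
\[
 \mathcal S=[-\varepsilon,\varepsilon]^G\times\cW_j^{\,R}\times[-\varepsilon,\varepsilon]^G .
\]
Let $\Xi$ be a centered Gaussian vector in $\RR^{n'}$ with covariance $\varsigma^2I$, where $\varsigma=(n')^2\varepsilon$. Fubini's theorem gives
\begin{equation}\label{eqfubini}
 \Vol(\cW_{j+1})=\int_{\RR^{n'}}\PP\{x+\Xi\in\cW_{j+1}\}\dd x
 \ge\Vol(\mathcal S)\inf_{x\in\mathcal S}\PP\{x+\Xi\in\cW_{j+1}\}.
\end{equation}

Fix $x\in\mathcal S$, and let $v$ be obtained by setting its first and last $G$ entries to zero. The vector $\psi=v-\varphi-x$ satisfies $\|\psi\|_2\le Cn'\varepsilon\le\varsigma$. Proposition~\ref{propstep} and the symmetry of $\cC(v)$ give
\[
\begin{aligned}
 \PP\{x+\Xi\in\cW_{j+1}\}
 &\ge\PP\{\Xi\in\psi+\cC(v)\}\\
 &=e^{-\|\psi\|_2^2/(2\varsigma^2)}\,
   \EE\bigl[\cosh(\langle\psi,\Xi\rangle/\varsigma^2);\ \Xi\in\cC(v)\bigr]
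 \ge e^{-1/2}\,\PP\{\Xi\in\cC(v)\}.
\end{aligned}
\]
The coordinate constraints in \eqref{eqslabs} hold together with probability at least $1/2$. The real and imaginary parts of $\Lambda\Xi$ at a node have standard deviation at most $C\varsigma\sqrt{n'}\le1$. Each remaining constraint therefore has probability at least $c(\varepsilon')^3$. By \v Sid\'ak's inequality and \eqref{eqnodes},
\begin{equation}\label{eqsmallball}
 \PP\{\Xi\in\cC(v)\}\ge\tfrac12\bigl(c(\varepsilon')^3\bigr)^{2\#\mathcal N}
 \ge\tfrac12\exp\bigl(-Cn'|\cK_{1/n}|\log n\bigr).
\end{equation}

\emph{Summation over the scales.}
Put $\lambda_j=-n_j^{-1}\log\Vol(\cW_j)$. Then $\lambda_j\ge0$ and $\lambda_0<\infty$. Since $\Vol(\mathcal S)=(2\varepsilon)^{2G}\Vol(\cW_j)^R$, $Rn\le n'$, and $G/n'\le2n^{-1/4}$, the preceding estimates yield
\[
 \lambda_{j+1}\le\lambda_j+C\bigl(n_j^{-1/4}+|\cK_{1/n_j}|\bigr)\log n_j .
\]
The terms $n_j^{-1/4}\log n_j$ are summable. For $j\ge1$, one has $\log n_j\le3\log(n_j/n_{j-1})$, so
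\[
 \sum_{j\ge1}|\cK_{1/n_j}|\log n_j
 \le3\sum_{j\ge1}\int_{1/n_j}^{1/n_{j-1}}\frac{|\cK_t|}t\dd t<\infty
\]
by \eqref{eqBC}. Hence $\lambda=\sup_j\lambda_j$ is finite.
\end{proof}

\section{Prescribed zeros and the sharp form of Kotani's theorem}\label{secsharp}
Independent concatenations of admissible words have a stationary limit with bounded solutions on $K$. The volume estimate makes the differential entropy rate of this limit finite, which forces nondeterminism. Combining the resulting potentials with Theorem~\ref{thmstructure} gives the two characterizations.

\subsection{The stationary limit}
For a shift-invariant probability $P$ on $[-B,B]^{\ZZ}$, let $\Ent_n(P)$ be the differential entropy of $(V_1,\ldots,V_n)$, with value $-\infty$ if there is no density. It is subadditive in $n$. As a function of $P$, it is concave and weakly upper semicontinuous, and
\[
 \Ent_n(tP+(1-t)P')\le t\Ent_n(P)+(1-t)\Ent_n(P')+\log2 .
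\]
Consequently, the entropy rate
$\ent(P)=\lim_n\Ent_n(P)/n=\inf_n\Ent_n(P)/n$ is affine and upper semicontinuous.

\begin{theorem}[Realization of Beurling--Carleson sets]\label{thmrealization}
Let $K\subset(0,2)$ be a Beurling--Carleson set and let $B>0$. There are an ergodic probability $P$ on $[-B,B]^{\ZZ}$ and a constant $C_0$ such that $\ent(P)>-\infty$ and
\begin{equation}\label{eqbounded}
 \|A_{[a,b]}(E,V)\|\le C_0
 \qquad(E\in K,\ a\le b)
\end{equation}
for every $V$ in the support of $P$. The potential is nondeterministic in both directions, and $L=0$ on $K$.
\end{theorem}
\begin{proof}
We may assume $K\ne\varnothing$ and $B\le1/2$. Apply Section~\ref{secwords} with $3/n_0\le B$, and take $C_0$ from Lemma~\ref{lemratios}. The sequences in $[-B,B]^{\ZZ}$ satisfying \eqref{eqbounded} form a compact shift-invariant set $\Omega_K$.

\emph{An invariant measure with finite entropy.}
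Concatenate independent words that are uniformly distributed on $\cW_j$, and shift the result by an independent uniform element of $\{1,\ldots,n_j\}$. Call the resulting invariant law $P_j$. A window of length $n$ meets at most $n/n_j+2$ words. The part of each word in the window has density at most $\Vol(\cW_j)^{-1}$, since $2B\le1$. Thus $(V_1,\ldots,V_n)$ has density at most $e^{\lambda(n+2n_j)}$ by Proposition~\ref{propvolume}, and $\ent(P_j)\ge-\lambda$.

Let $P_\infty$ be a weak limit point of $(P_j)$. Upper semicontinuity gives $\ent(P_\infty)\ge-\lambda$. A fixed interval $[a,b]$ lies inside a single word with $P_j$-probability tending to one. In that case Lemma~\ref{lemratios} gives $\sup_{E\in K}\|A_{[a,b]}(E,V)\|\le C_0$. This condition is closed, so $P_\infty(\Omega_K)=1$.

\emph{Ergodicity and nondeterminism.}
An affine upper semicontinuous function on a nonempty compact convex set attains its maximum at an extreme point. Applying this to $\ent$ on the invariant probabilities of $\Omega_K$ gives an ergodic $P$ on $\Omega_K$ with $\ent(P)\ge-\lambda$.

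Let $\sigma_n^2=\EE(V_0-\EE[V_0\mid V_{-n},\ldots,V_{-1}])^2$. The Gaussian law maximizes entropy at a given variance, so
\[
 \Ent_{n+1}(P)-\Ent_n(P)\le\tfrac12\log(2\pi e\,\sigma_n^2).
\]
Martingale convergence gives $\sigma_n\to\sigma$. Averaging over $n$ yields $\sigma^2\ge e^{-2\lambda}/(2\pi e)>0$. The same argument applies to the reflected process. Finally, \eqref{eqbounded} gives $L=0$ on $K$.
\end{proof}

\subsection{Characterization of the exceptional sets}
Adding a constant to the potential translates the energy. Theorem~\ref{thmrealization} therefore applies, up to such a constant, to every Beurling--Carleson set of diameter less than two. In the next two theorems, all potentials are bounded and ergodic.

\begin{theorem}[Sets of bounded solutions]\label{thmtransparent}
For a compact set $K\subset\RR$ of diameter less than two, the following conditions are equivalent:
\begin{enumerate}
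\item $K$ is a Beurling--Carleson set;
\item some nondeterministic potential satisfies \eqref{eqbounded} almost surely, for some constant $C_0$;
\item for some nondeterministic potential and some $C,\alpha>0$, one has $L(E+iy)\le Cy^\alpha$ for all $E\in K$ and $0<y\le1$.
\end{enumerate}
If $K$ has positive capacity and a H\"older continuous Green function $g_K$ with pole at infinity, these conditions are also equivalent to
\begin{enumerate}[start=4]
\item $L=0$ on $K$ for some nondeterministic potential.
\end{enumerate}
\end{theorem}
\begin{proof}
Theorem~\ref{thmrealization} gives (i)$\Rightarrow$(ii). Under (ii), expansion in powers of $y$ gives
$\|A_{[1,n]}(E+iy,V)\|\le C_0(1+C_0y)^n$ for $E\in K$. Thus (iii) holds with $\alpha=1$. Under (iii), $K$ lies in one of the sets \eqref{eqKp}, so Theorem~\ref{thmstructure} gives (i).

Clearly (iii) implies (iv). Under (iv), the function $L-g_K$ is subharmonic off $K$, is bounded near infinity, and has nonpositive upper limits on $K$. The maximum principle gives $L\le g_K$, and H\"older continuity of $g_K$ gives (iii).
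\end{proof}

\begin{theorem}[Sharp form of Kotani's theorem]\label{thmsharp}
The following statements hold.
\begin{enumerate}
\item Let $\mu$ be a Borel measure on $\RR$ that vanishes on Borel sets of Hausdorff dimension zero. Then $\mu(\cZ)=0$ for every nondeterministic potential if and only if $\mu$ vanishes on every Beurling--Carleson set.
\item Let $h$ be a regular gauge. Then $\cH^h(\cZ)=0$ for every nondeterministic potential if and only if $\int_0\dd t/h(t)=\infty$.
\end{enumerate}
In particular, there are nondeterministic potentials with $\dim_H\cZ=1$.
\end{theorem}
\begin{proof}
If $\mu$ vanishes on Beurling--Carleson sets, then Theorem~\ref{thmstructure} gives $\mu(\cZ)=0$. Conversely, suppose that $\mu(K)>0$ for such a set $K$. Then $\mu(K\cap[a,a+1])>0$ for some $a$, and Theorem~\ref{thmrealization} gives a nondeterministic potential with $K\cap[a,a+1]\subset\cZ$. This proves (i).

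Since $h(t)=O(t^\alpha)$, the measure $\cH^h$ vanishes on sets of dimension zero. Assertion (ii) follows from (i) and Lemma~\ref{lemgauge}. For the last assertion, take $h(t)=t\log^2(1/t)$.
\end{proof}

\begin{remark}[Scope]
The exact characterization of the compact subsets of $\cZ$ in Theorem~\ref{thmtransparent}(iv) uses the regularity of $g_K$. We do not determine which sets of dimension zero can occur in $\cZ$. The constructed potentials take a continuum of values, and we do not claim that their exponent is positive everywhere off $K$. Whether the converse holds for finitely valued potentials is left open. Some restriction on the size of $K$ is necessary, since the inequality $L\le g_K$ forces the capacity of $K$ to be at most one.
\end{remark}

\begin{example}[A threshold among Cantor sets of dimension one]
For $\beta>0$, let $K(\beta)\subset[0,1]$ be the symmetric Cantor set whose $n$th generation consists of $2^n$ intervals of length $\ell_n=2^{-n}(n+1)^{-\beta}$. It is Lebesgue null and has dimension one. The gauge $h(t)=t\log^\beta(1/t)$ satisfies $h(\ell_n)\asymp2^{-n}$ for large $n$. The proof of Lemma~\ref{lemgauge} therefore gives $\cH^h(K(\beta))>0$ and $|K(\beta)_t|\le C\log^{-\beta}(1/t)$ for small $t$.

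If $\beta\le1$, Theorem~\ref{thmsharp}(ii) shows that every potential with $L=0$ on $K(\beta)$ is deterministic. If $\beta>1$, Theorem~\ref{thmtransparent} provides a nondeterministic potential for which all solutions are bounded at every energy of $K(\beta)$.
\end{example}

\appendix
\section{Perturbed exponential bases}\label{appbasis}
The functions \eqref{eqpm} need not be close to $e^{im\theta}$, because the phase errors accumulate. Their Gram matrix depends only on phase differences, however, and it remains close to the identity. This yields the expansion used in Lemma~\ref{lemcorrection}. We equip $\TT$ with normalized Lebesgue measure.

\begin{lemma}[Expansion with localized coefficients]\label{lembasis}
There are $\eta_*,C>0$, depending only on $r$, with the following property. Let $\ell\ge1$. Let $\alpha_m,\gamma_m\in C^r(\TT,\RR)$ vanish for $m$ outside a finite set of positive integers, and suppose that $\|\alpha_m\|_{(\ell)},\|\gamma_m\|_{(\ell)}\le\eta_*$. Define $p_m$ by \eqref{eqpm}. Then:
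\begin{enumerate}
\item the map $S\varphi=\sum_{m\in\ZZ}\varphi_mp_m$ is an isomorphism from $\ell^2(\ZZ)$ onto $L^2(\TT)$, with $\|S^{-1}\|\le\sqrt2$;
\item if $g\in C^r(\TT)$ satisfies $|g^{(s)}|\le\ell^s$ for $0\le s\le r$, then $\varphi=S^{-1}(gp_k)$ satisfies
\[
 |\varphi_m|\le C(1+|m-k|/\ell)^{-(r-3)}\qquad(m,k\in\ZZ).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{The Gram matrix.}
For $d=k-m\ne0$, write $p_k\overline{p_m}=ae^{id\tau}$. Here $a=(1+\alpha_k)(1+\alpha_m)$, and $\tau(\theta)-\theta$ is the average of $|d|$ of the functions $\gamma_l$. Hence
\[
 \|a-1\|_{(\ell)}\le C\eta_*,\qquad\|\tau-\theta\|_{(\ell)}\le\eta_*,\qquad\tau'\ge\tfrac12 .
\]
With $\mathcal Db=(b/\tau')'$, integration by parts gives, for $b\in C^r(\TT)$ and $s\le r-1$,
\begin{equation}\label{eqparts}
 \Bigl|\int_\TT be^{id\tau}\Bigr|\le|d|^{-s}\|\mathcal D^sb\|_\infty .
\end{equation}
The function $\mathcal D^sb$ is a linear combination, with coefficients depending only on $s$, of terms
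\[
 \frac{b^{(s_0)}\tau^{(s_1+1)}\cdots\tau^{(s_q+1)}}{(\tau')^{s+q}},
 \qquad s_0+\cdots+s_q=s,\quad s_1,\ldots,s_q\ge1 .
\]
For $b=a$ and $s\ge2$, every term contains a derivative of $a$ or a higher derivative of $\tau$. By \eqref{eqnorm}, it is at most $C\eta_*\ell^{s-2}$.

Put $\mathsf w(d)=(1+|d|/\ell)^{r-3}$ and $\Gamma_{mk}=\int p_k\overline{p_m}$. Using \eqref{eqparts} with $s=2$ and $s=r-1$, we obtain
\[
 |\Gamma_{mk}|\le\frac{C\eta_*}{d^2\,\mathsf w(d)}\quad(d\ne0),
 \qquad|\Gamma_{mm}-1|\le C\eta_* .
\]
The weight $\mathsf w$ is submultiplicative. Thus
$\|M\|_{\mathsf w}=\sum_d\mathsf w(d)\sup_m|M_{m,m+d}|$ is a Banach algebra norm dominating the operator norm. For small $\eta_*$, we have $\|\Gamma-I\|_{\mathsf w}\le1/2$. It follows that $S$ is bounded, $S^*S=\Gamma\ge\frac12I$, and $\|\Gamma^{-1}\|_{\mathsf w}\le2$.

\emph{Completeness.}
For $0\le t\le1$, define $S_t$ using $t\alpha_m$ and $t\gamma_m$. The bound $S_t^*S_t\ge\frac12I$ holds for every $t$. The map $t\mapsto S_t$ is norm continuous. Indeed, $p_m=e^{im\theta}$ for $m\le0$, and for all large $m$ the function $p_m$ is $e^{im\theta}$ times the single factor $\exp(it\sum_l\gamma_l)$. The operator $S_0$ is unitary, and an invertible $S_t$ remains invertible under perturbations of norm less than $1/\sqrt2$. Finitely many steps show that $S_1$ is invertible, which proves (i).

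\emph{Decay of the coefficients.}
For $b=ga$, the displayed terms are at most $C\ell^s$. Using \eqref{eqparts} with $s=0$ and $s=r-3$ gives
$|(S^*(gp_k))_m|\le C/\mathsf w(m-k)$. Since $S^{-1}=\Gamma^{-1}S^*$,
\[
 |\varphi_m|\le C\sum_l\frac{|(\Gamma^{-1})_{ml}|}{\mathsf w(l-k)}
 \le\frac{C\|\Gamma^{-1}\|_{\mathsf w}}{\mathsf w(m-k)} .
\]
This proves (ii).
\end{proof}

\end{document}
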